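\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Coro}[Theo]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{assu}[subsubsection]{Assumption}
\newtheorem{defn}[subsubsection]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\KK}{\mathbb K}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\G}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\mm}{\mathfrak m}
\newcommand{\tv}{\tilde v}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}

\title{Sections of Galois groups of function fields}
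\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}


\begin{abstract}
We prove the section conjecture of Bogomolov, Rovinsky and Tschinkel for abelian-by-central Galois groups of function fields. It holds over every algebraically closed field, and already modulo $\ell$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Setup}

Let $k$ be an algebraically closed field, $\ell$ a prime invertible in $k$, and $\Lambda$ one of the rings $\Z/\ell^n$, $\Z_\ell$. For a field $K\supset k$, let $\G^a_K$ be the largest abelian quotient of its absolute Galois group that is a $\Lambda$-module. Let $\G^c_K$ be the largest quotient that is a central extension of $\G^a_K$ by a $\Lambda$-module. Two elements of $\G^a_K$ form a \emph{commuting pair} if their lifts to $\G^c_K$ commute. We trivialize the roots of unity in $k$, so that
$$
\G^a_K=\Hom(K^*,\Lambda).
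$$
The perfect closure of $K$ is denoted by $K^i$. Elements of $\G^a_K$ extend uniquely to its multiplicative group.

\subsection*{Main theorem}

Bogomolov and Tschinkel proved that commuting pairs come from valuations \cite{Bog,BT02}. It is now known that $\G^a_K$ and its commuting pairs determine a function field $K/\Fb$ of dimension $\ge2$, up to inseparability \cite{BT08,BT11,Pop12}. Recent preprints reconstruct such fields from abelian-by-central data over any $k$, also modulo $\ell$ \cite{O1,O2}. These results concern isomorphisms. Our main theorem concerns arbitrary homomorphisms over a common base.

\begin{Theo}\label{thm:main}
Let $F\subset L$ be function fields over $k$, with $F$ of transcendence degree $\ge2$, and let $K$ be any extension of $F$. Let
$$
\phi:\G^a_L\to\G^a_K
$$
be a continuous homomorphism compatible with the restriction maps to $\G^a_F$. Then $\phi$ preserves commuting pairs if and only if there is a place $\wp:K\to L^i\cup\{\infty\}$, identical on $F$, such that
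$$
\phi(\sigma)(f)=\sigma(\wp(f))\qquad\text{whenever }\sigma\in\G^a_L\text{ and }\wp(f)\neq0,\infty.
$$
This place is unique.
\end{Theo}

Bogomolov, Rovinsky and Tschinkel single out a Galois criterion for rational sections of fibrations as the main open problem of the program. Their conjecture \cite[Conjecture 1]{BRT} is the case $\Lambda=\Z_\ell$ of the following statement.

\begin{Coro}\label{coro:brt}
Let $X\to Y$ be a proper dominant morphism of $k$-varieties with $\dim Y\ge2$. Suppose that $\G^a_{k(X)}\to\G^a_{k(Y)}$ has a continuous section preserving commuting pairs. Then $X\to Y$ has a rational section over a finite purely inseparable extension of $k(Y)$.
\end{Coro}

The bound on $\dim Y$ is necessary: the pro-$\ell$ Galois group of the function field of a curve is free, so every fibration over a curve admits such a section. The method also applies over nonclosed fields, for instance to $F=\Q(x_1,x_2)$.

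\begin{Theo}\label{thm:fields}
Let $k_0$ be a field of characteristic $\neq\ell$ that is not algebraic over a finite field. Let $F\subset L$ be finitely generated extensions of $k_0$, with $F$ of transcendence degree $\ge2$, and let $K$ be any extension of $F$. If there is a homomorphism of graded $K^M_*(F)/\ell$-algebras
$$
K^M_*(K)/\ell\to K^M_*(L)/\ell,
$$
then there is a place $K\to L^i\cup\{\infty\}$ identical on $F$. In particular, a proper $F$-variety $X$ has an $F^i$-point if $K^M_*(F)/\ell\to K^M_*(F(X))/\ell$ has a retraction.
\end{Theo}

The closest earlier results are in \cite{BT13,BRT}. They treat ``rational'' sections, whose duals map $K^*/k^*$ into $L^*/k^*$ and not only into its completion. Bresciani \cite{Bre} and Pop \cite{Pop26} prove section conjectures for curves, for sections that lift over an additional variable. We need no hypothesis of either kind.

\subsection*{Structure of the proof}

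Modulo $\ell$, the dual of $\phi$ is a homomorphism $\xi:K^*\to L^*/\ell$ compatible with the Steinberg relation (Section~\ref{sect:classes}). Fix $t\in K$ and put $g_c=\xi(t-c)$ for constants $c$. We look for a function $\theta$ such that $g_c$ is the class of $\theta-c$. The difficulty is that nothing bounds the divisors of the $g_c$, and that the vanishing of symbols modulo $\ell$ does not imply algebraic dependence.

If $\theta$ existed, each curve $y^\ell=f(x)$ would have a point over the field $L(\sqrt[\ell]{\xi(f(t))})$. We first find a suitable point on its Jacobian (Proposition~\ref{prop:jac}). The obstruction is a Brauer class on a product of two varieties. The Steinberg relations involving $t-a$, for $a\in F$, essentially kill this class on every hypersurface $x=a$. Section~\ref{sect:tate} develops the specialization argument that passes from these hypersurfaces to the product. It works over $\Fb$ as well, where no closed fibre is generic.

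Thus many cyclic covers of a model of $L$ are irregular. Products of eigenclasses in their $H^1$ descend to a fixed variety, whose $H^2$ is too small to hold them. This mechanism goes back to the theorem of de Franchis on irregular double planes; compare \cite{CL}. A theorem of Castelnuovo--de Franchis type, valid in all characteristics, then shows that all $g_c$ come from one curve (Proposition~\ref{prop:pencil}). In Section~\ref{sect:val} we use the valuations attached to commuting pairs to find $\theta$ on this curve and to construct the place.

\section{Classes of homomorphisms}\label{sect:classes}

\subsection{Notations}\label{sect:nota}

Let $p$ be the characteristic exponent of $k$. Powers of $p$ may have negative exponents. Varieties are irreducible and defined over $k$. A \emph{divisor} of a function field $L/k$ is the valuation $v$ defined by a prime divisor on a normal model; its residue field is $Lv$. A \emph{pencil} in $L$ is a subfield $E\supset k$ of transcendence degree $1$ that is algebraically closed in $L$. Then $L/E$ is regular and $E^*/\ell\subset L^*/\ell$.

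Put $\hat L^*=L^*/\ell^n$ or $\varprojlim L^*/\ell^m$, according to $\Lambda$. We write this group additively and denote by $[b]$ the class of $b$. It does not change under purely inseparable extensions, so $[b]$ makes sense for nonzero $b\in L^i$. For $z\in\hat L^*$, let $z_v$ be its image in the corresponding completion of $L^*/(1+\mm_v)$. If $b$ is a $v$-unit, $[b]_v$ is the class of its residue. We use three standard facts.

\begin{itemize}
\item For function fields $M\subset M'$, the kernel of $M^*/\ell\to M'^*/\ell$ is finite. Hence, for $z\in M\setminus k$, the classes $[z-c]$, with $c$ in an infinite subset of $k$, span an infinite subspace of $M^*/\ell$.
\item For a dominant morphism from a smooth variety to a curve, the multiplicities of the components of a general fibre are powers of $p$.
\item (Bertini, \cite[6.3, 7.1]{Jou}.) If a morphism from a variety $Y$ to $\mathbb P^N$ has image of dimension $\ge2$, the preimage of a general hyperplane is irreducible. If $Y$ is projective, the preimage of every hyperplane is connected.
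\end{itemize}

\subsection{Definitions}

\begin{assu}
Throughout, $k_0\subset k$ is a perfect subfield over which $k$ is algebraic, and $k_0=k$ if $k=\Fb$. Further, $L/k$ is a function field, $x_1,x_2\in L$ are algebraically independent over $k$, and $K$ is an extension of
$$
F_0:=k_0(x_1,x_2).
$$
\end{assu}

For Theorem~\ref{thm:main} only the case $k_0=k$ is needed.

\begin{defn}
A homomorphism $\xi:K^*\to\hat L^*$ is a \emph{Steinberg homomorphism} if $\xi(b)=[b]$ for $b\in F_0^*$, and
\begin{equation}\label{eqn:st}
v(\xi(1-f))\,\xi(f)_v=v(\xi(f))\,\xi(1-f)_v
\end{equation}
for all $f\in K\setminus\{0,1\}$ and all divisors $v$ of $L$. A place $\wp:K\to L^i\cup\{\infty\}$, identical on $F_0$, \emph{induces} $\xi$ if $\xi(f)=[\wp(f)]$ whenever $\wp(f)\ne0,\infty$.
\end{defn}

\begin{thm}\label{thm:st}
Every Steinberg homomorphism is induced by a unique place.
\end{thm}

The proof is completed in Section~\ref{sect:places}. Since $\xi$ extends uniquely to a Steinberg homomorphism on $K^i$, we may assume that $K$ is perfect. After adjoining $p$-power roots of $x_1,x_2$ to $F_0$ and $L$, we may also assume that $L/k(x_1,x_2)$ is separable. We do both.

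\subsection{First properties}

\begin{lemm}\label{lemm:bertini}
Let $u,e\in L^*$. There exist $b\in F_0^*$ and a divisor $v$ such that $u,e$ are $v$-units and $v(u-b)$ is a power of $p$. If $e$ is not an $\ell$-th power, we can arrange that its residue is not an $\ell$-th power.
\end{lemm}

\begin{proof}
Take a smooth model on which $x_1,x_2,u^{\pm1},e^{\pm1}$ are regular, and its connected \'etale cover with function field $L(\sqrt[\ell]e)$. Put $b=\lambda_0+\lambda_1x_1+\lambda_2x_2$, choosing first $\lambda_1,\lambda_2$ and then $\lambda_0$ general in $k_0$. By Bertini, the divisor $u=b$ is irreducible on the model and on the cover. Its multiplicity is a power of $p$.
\end{proof}

\begin{lemm}\label{lemm:unique}
At most one place induces $\xi$.
\end{lemm}

\begin{proof}
Suppose that $\wp_1,\wp_2$ induce $\xi$ and differ on $f$. After a fractional linear transformation over $k_0$ and a power of Frobenius, the elements $u_j=\wp_j(f)$ lie in $L^*$. Apply Lemma~\ref{lemm:bertini} with $u=u_1$ and $e=u_1-u_2$. Then $v(u_1-b)$ is prime to $\ell$ and $v(u_2-b)=0$. But $[u_1-b]=\xi(f-b)=[u_2-b]$.
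\end{proof}

\begin{lemm}\label{lemm:rigid}
Let $\cO\subset K$ be a local ring containing $F_0$, and $f\mapsto\bar f$ a local $F_0$-homomorphism $\cO\to L^i$. Put $\epsilon(f)=\xi(f)-[\bar f]$ for $f\in\cO^*$. Then $\epsilon=0$ in each of the following cases:
\begin{itemize}
\item[(a)] $\epsilon$ takes values in $\ell\hat L^*$;
\item[(b)] $\Lambda=\Z/\ell$ and $\epsilon$ takes values in $E^*/\ell$, for a pencil $E$.
\end{itemize}
\end{lemm}

\begin{proof}
Suppose that $\epsilon(f)\neq0$; we may assume that $\bar f\in L$. For a suitable $m$, reduce everything modulo $\ell^{m+1}$, so that $\epsilon(f)=\ell^m[e]$ with $e\in L^*$ not an $\ell$-th power. In case (b), take $e\in E$. Choose $b,v$ as in Lemma~\ref{lemm:bertini} for $u=\bar f$, and replace $f$ by $f/b$. Now $[\bar f]_v=0$ and $v(1-\bar f)$ is a power of $p$; in particular $1-f\in\cO^*$.

In case (b), $v$ is trivial on $E$, because the unit $e\in E$ has nonconstant residue. So in both cases $v(\epsilon(1-f))$ is divisible by $\ell$, and $v(\xi(1-f))$ is invertible. As $v(\xi(f))=0$, equation~\eqref{eqn:st} gives $\ell^m[e]_v=0$. Thus the residue of $e$ is an $\ell$-th power, a contradiction.
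\end{proof}

By case (a), a place that induces $\xi$ modulo $\ell$ induces $\xi$. We therefore take $\Lambda=\Z/\ell$ in the proof of Theorem~\ref{thm:st}. Then \eqref{eqn:st} says that $\xi(f)\cup\xi(1-f)\in H^2(L,\Z/\ell)$ is \emph{unramified}, i.e., has zero residue at every divisor.

\begin{lemm}\label{lemm:relation}
Let $t\in K\setminus F_0$ and $g_c=\xi(t-c)$ for $c\in k_0$. For every $a\in F_0\setminus k_0$ we have, modulo unramified classes,
$$
[a-c]\cup g_c\equiv\xi(t-a)\cup(g_c-[a-c]).
$$
\end{lemm}

\begin{proof}
Take $f=(t-a)/(c-a)$, so that $1-f=(c-t)/(c-a)$, and expand. The cup product is alternating because $[-1]=0$.
\end{proof}

\section{Tate classes}\label{sect:tate}

\subsection{Galois modules}

Any finite collection of varieties and morphisms descends to a finitely generated field $k_1\subset k$, whose absolute Galois group $\Gal(k_1)$ acts on their cohomology. We enlarge $k_1$ freely; this replaces the acting group by an open subgroup. Cohomology has coefficients in $\Q_\ell$ unless indicated otherwise.

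A \emph{Tate vector} is a vector fixed by an open subgroup. A $\Q_\ell$-representation is \emph{Tate-free} if no open subgroup has a nonzero trivial subquotient in it. We call $V,V'$ \emph{disjoint} if $V^\vee\otimes V'$ is Tate-free. These properties pass to subquotients and extensions.

By weights, $H^1$ of a smooth variety is Tate-free, and $H^1$ of an abelian variety $J$ is disjoint from $\Q_\ell(-1)$. Also $H^1(J)^\vee\simeq H^1(J)(1)$. By purity, a class in $H^2$ of a smooth variety that vanishes on a dense open subset is a combination of divisor classes. Divisor classes are Tate vectors of $H^2(\,\cdot\,,\Z_\ell(1))$.

\begin{lemm}\label{lemm:tate}
Let $U$ be a smooth variety, $J$ an abelian variety, and
$$
\Psi\in\Hom(H^1(J,\Z_\ell),H^1(U,\Z_\ell))
$$
a Tate vector. There is a morphism $\psi:U\to J$ with $\psi^*\equiv\Psi$ modulo $\ell$.
\end{lemm}

\begin{proof}
By the theorem of Tate, Zarhin, Mori and Faltings, an equivariant map between Tate modules of abelian varieties over $k_1$ is a $\Z_\ell$-linear combination of homomorphisms \cite{Tate,MB,FW}. Let $T$ be a smooth projective, generically \'etale alteration of a compactification of $U$ \cite{dJ}. By weights, the pull-back of $\Psi$ to an open subset of $T$ takes values in $H^1(T,\Z_\ell)$. Hence it is a combination of maps induced by morphisms $T\to J$. The traces of these are rational maps from $U$ to $J$, hence morphisms.

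So some $\ell^m\Psi$ is a $\Z_\ell$-linear combination of maps induced by morphisms $U\to J$. Approximating the coefficients by integers gives $\psi_1$ with $\psi_1^*\equiv\ell^m\Psi$ modulo $\ell^{m+1}$. The cover $\ell^m:J\to J$ splits over $\psi_1$. Thus $\psi_1=\ell^m\psi$, and $\psi$ is the required morphism.
\end{proof}

\subsection{Specialization}

Let $B\subset\A^1_{k_1}$ be a nonempty open subset and $\Pi=\pi_1(B)$. If $k\neq\Fb$, we arrange that $k_1$ is finite and separable over an infinite finitely generated subfield of $k_0$. We will use the following property of a finite quotient $Q$ of $\Pi$:

\begin{itemize}
\item[(D)] Every cyclic subgroup of $Q$, and even $Q$ itself if $k\neq\Fb$, lies in the image of a decomposition group of a closed point of $B$ given by some $u\in k_0$.
\end{itemize}

For $k=\Fb$ this is Chebotarev's theorem. Otherwise it is Hilbert's irreducibility theorem \cite[12.2.3, 13.4.2]{FJ}.

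\begin{lemm}\label{lemm:avoid}
Let $\cV$ be a lisse $\Q_\ell$-sheaf on $B$. Suppose that some element of $\Pi$ has no root of unity among its eigenvalues on $\cV$. Then $\cV_u$ is Tate-free for some $u\in k_0$ lying in $B$.
\end{lemm}

\begin{proof}
Only finitely many roots of unity have bounded degree over $\Q_\ell$. Hence the condition on $\gamma\in\Pi$ reads $\det(\gamma^e-1)\neq0$, for a fixed $e$. It is open, so by (D) it holds for an element of a decomposition group.
\end{proof}

Over infinite finitely generated fields, arguments like the next one are familiar from the specialization of N\'eron--Severi and Brauer groups \cite{And,HW,Amb}. Over $\Fb$ we replace the generic closed point by a limit of Frobenius elements.

\begin{prop}\label{prop:spec}
Let $W\to\A^1$ be a smooth morphism of varieties and $\mathcal B\subset H^2(W,\Z/\ell)$ a subset. Suppose that for every $s\in k_0^*$ some member of $\mathcal B$ vanishes on a dense open subset of the fibre $W_s$. Then some member of $\mathcal B$ restricts on $W_0$ to the reduction of a Tate vector of $H^2(W_0,\Z_\ell(1))$.
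\end{prop}

\begin{proof}
Assume that $\Gal(k_1)$ acts trivially on the finite group $H^2(W,\Z/\ell)$. By generic base change \cite{SGA}, there is an open $B\subset\A^1\setminus0$ over which the higher direct images of $\Z/\ell$, hence of all $\Z/\ell^n$, are lisse and commute with base change. The group $\Pi$ acts on
$$
M=H^2(W_{\bar\eta},\Z_\ell(1)),
$$
where $\bar\eta$ is the geometric generic point. Let $M_{\mathcal B}\subset M$ be the compact set of vectors whose reduction is the restriction of a member of $\mathcal B$.

Let $\Pi_n$ be the kernel of the action on $M/\ell^nM$. Fix $N\ge2$ such that $\ell^NM$ is torsion free. A vector $m$ fixed by a power of $\gamma\in\Pi_N$ is fixed by $\gamma$. Indeed, no eigenvalue of $\gamma$ is a root of unity $\neq1$, so $\gamma m-m$ is a torsion element of $\ell^NM$.

Choose a closed subgroup $H$ of the decomposition group at $0\in\A^1$ that maps into $\Pi_N$ and onto an open subgroup of $\Gal(k_1)$. If $k=\Fb$, choose it procyclic. Let $n\ge N$. By (D), there is an $s\in k_0^*$ with a decomposition group $\cD_s$ such that the image of $H$ lies in $\cD_s\Pi_n$, hence in $(\cD_s\cap\Pi_N)\Pi_n$. The hypothesis on $W_s$ provides a combination of divisor classes in $M_{\mathcal B}$. It is fixed by an open subgroup of $\cD_s$, hence by $\cD_s\cap\Pi_N$. So it is fixed by $H$ modulo $\ell^n$. By compactness, $H$ fixes a vector of $M_{\mathcal B}$.

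Finally, let $\bar\cO$ be the valuation ring of the chosen place of $\bar\eta$ over $0$. By smooth base change, $W_{\bar\cO}$ and $W_{\bar\eta}$ have the same cohomology. Restriction to the closed fibre gives an $H$-equivariant map $M\to H^2(W_0,\Z_\ell(1))$, compatible with classes coming from $W$. The image of our vector is as required.
\end{proof}

\subsection{Monodromy}

\begin{lemm}\label{lemm:divisor}
Let $L'/L$ be a finite separable extension, $\mathcal S\subset L'^*/\ell$ a finite set and $J$ an abelian variety. There exist a smooth model $U$ of $L'$ with $\mathcal S\subset H^1(U,\Z/\ell)$, an open subset $U'\subset U$, and a function $a\in F_0$, regular on $U'$, such that
\begin{itemize}
\item the zero scheme $D\subset U'$ of $a$ is a smooth irreducible divisor;
\item $H^1(U,\Z/\ell)\to H^1(D,\Z/\ell)$ is injective;
\item the cokernel of $H^1(U)\to H^1(D)$ is disjoint from $H^1(J)$.
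\end{itemize}
\end{lemm}

\begin{proof}
Let $Z$ be a smooth projective model of the algebraic closure of $k(x_1,x_2)$ in $L'$. The extension $L'/k(Z)$ is regular. So we can choose an open $Z^\circ\subset Z$, \'etale over $\A^2$, and a smooth surjection $h:U\to Z^\circ$ with connected fibres and a finite \'etale multisection. Shrinking, we may assume that $\mathcal S\subset H^1(U,\Z/\ell)$ and that $\mathcal R=R^1h_*\Q_\ell$ is lisse and commutes with base change. The multisection makes $H^2(Z^\circ)\to H^2(U)$ injective, so the Leray sequence is
$$
0\to H^1(Z^\circ)\to H^1(U)\to H^0(Z^\circ,\mathcal R)\to0.
$$

Embed $Z$ so that Lefschetz pencils exist, and let $C$ be a general hyperplane section. By Bertini, the finitely many connected cyclic \'etale covers of $U$ of degree $\ell$ remain irreducible over $C$. So does the cover of $Z^\circ$ defined by the Frattini quotient of the monodromy group of $\mathcal R$, which is finite. Hence $\mathcal R$ has the same invariants on $Z^\circ$ and on any dense open subset of $C\cap Z^\circ$.

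Take a Lefschetz pencil whose general member has these properties. Its geometric monodromy on $H^1(C)/H^1(Z)$ is open in the symplectic group \cite[5.10]{W1}, \cite[4.3.9]{W2}, and is trivial on the constant sheaf $H^1(J)$. By Lemma~\ref{lemm:avoid}, we can choose the member $C$ so that $H^1(C)/H^1(Z)$ is disjoint from $H^1(J)$.

Let $a\in k_0[x_1,x_2]$ be an irreducible polynomial vanishing on the image of $C\cap Z^\circ$. Since $k_0$ is perfect, its divisor on $Z^\circ$ is reduced. Remove the other components of this divisor from $Z^\circ$, and let $U'$ be the preimage of what remains. Then $D=h^{-1}(C')$ for a dense open $C'\subset C$, and the first two claims hold. Comparing the Leray sequences of $U$ and $D$, we see that the cokernel in the third claim is a quotient of $H^1(C')/H^1(Z)$. This is an extension of copies of $\Q_\ell(-1)$ by $H^1(C)/H^1(Z)$.
\end{proof}

For $f\in k(x)^*$ not an $\ell$-th power, let $X_f$ be the smooth projective curve $y^\ell=f(x)$, and $J_f$ its Jacobian.

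\begin{lemm}\label{lemm:poch}
Let $P,Q\in k_0[x]$ be coprime and squarefree, of positive degrees divisible by $\ell$, and let $V$ be a $\Q_\ell$-representation of $\Gal(k_1)$. There is a $u\in k_0$, not a root of $PQ$, such that
$$
H^1(X_{PQ/(x-u)}),\qquad H^1(X_{P/(x-u)}),\qquad V
$$
are pairwise disjoint.
\end{lemm}

\begin{proof}
As $u$ varies, the first two spaces form lisse sheaves $\cV',\cV''$. Over $\overline\Q_\ell$ they split according to the nontrivial characters $\chi$ of the covering group. The summands are Jordan--Pochhammer systems: the middle convolutions of $\mathcal L_{\chi(PQ)}$, respectively $\mathcal L_{\chi(P)}$, with $\mathcal L_{\chi^{-1}}$. They are tame and geometrically irreducible, of ranks $\deg PQ$ and $\deg P$. Their local monodromy at each root of $PQ$, respectively $P$, is a transvection \cite[3.3.3, 3.3.6, 5.1.5]{Ka96}.

Let $G$ be the Zariski closure of the geometric monodromy group of $\cV'\oplus\cV''$. It is generated by unipotent elements, hence connected. On each summand it acts through a connected irreducible group generated by transvections, which is $\mathrm{SL}$ or $\mathrm{Sp}$ \cite[Theorem 1.5]{Ka90}. The closed normal subgroup generated by the local monodromies at the roots of $Q$ is connected. It acts trivially on $\cV''$, and through the full group $\mathrm{SL}$ or $\mathrm{Sp}$ on each summand of $\cV'$.

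Hence, for any $e\ge1$, the open condition $\det(\gamma^e-1)\neq0$ on $G$ is nonempty for each of $\cV'$, $\cV''$ and $\cV'\otimes\cV''^\vee$. Some element of the geometric fundamental group satisfies all three, and it acts trivially on $V$. Apply Lemma~\ref{lemm:avoid} to
$$
(\cV'\otimes\cV''^\vee)\oplus((\cV'\oplus\cV'')\otimes V^\vee).\qedhere
$$
\end{proof}

\section{Cyclic covers and geometry}

In this section $\xi:K^*\to L^*/\ell$ is a Steinberg homomorphism, $t\in K\setminus F_0$, and $g_c=\xi(t-c)$ for $c\in k_0$.

\subsection{Points on Jacobians}

Let $S\subset k_0$ be finite and
$$
f=\prod_{c\in S}(x-c)^{m_c},
$$
where the $m_c$ and their sum are prime to $\ell$. The cover $X_f\to\mathbb P^1$ is totally ramified over $S\cup\{\infty\}$. So the classes $e_c=[x-c]$ lie in $H^1(X_f,\Z/\ell)$, and the only relation among them is $\sum m_ce_c=0$. Put
$$
L_f=L\bigl(\sqrt[\ell]{\xi(f(t))}\bigr).
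$$

\begin{prop}\label{prop:jac}
There is a point $\psi\in J_f(L_f)$ such that the image of
$$
\psi^*:H^1(J_f,\Z/\ell)\to L_f^*/\ell
$$
is the span of the $g_c$, $c\in S$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lemm:divisor} to $L_f$, the classes $g_c$ and $J_f$, obtaining $U,U',a,D$. Let $X^\circ\subset X_f$ be the complement of the fibres of $x$ over $S\cup\{0,\infty\}$. Put
$$
W=U'\times X^\circ,\qquad\beta=\sum_{c\in S}m_c\,e_c\cup g_c\in H^2(W,\Z/\ell).
$$
The morphism $a/x:W\to\A^1$ is smooth, since $da\neq0$ along $D$ and $x$ is \'etale on $X^\circ$. Its fibre over $0$ is $D\times X^\circ$.

For $s\in k_0^*$, the fibre $W_s$ is \'etale over $U'$, and $x=a/s$ on it. By Lemma~\ref{lemm:relation}, at its generic points $\beta$ equals
$$
\xi(t-a/s)\cup\bigl(\xi(f(t))-[f(a/s)]\bigr)+\delta,
$$
where $\delta$ is an unramified class of $L$. The first term vanishes, because both $\xi(f(t))$ and $f(a/s)$ become $\ell$-th powers on $W_s$. By purity, the image of $\delta$ over $L_f$ extends to $U'$. So Proposition~\ref{prop:spec} applies to
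$$
\mathcal B=\beta+H^2(U',\Z/\ell).
$$
Take the K\"unneth component of type $(1,1)$ on $D\times X^\circ$, to which $H^2(U',\Z/\ell)$ does not contribute. We obtain a Tate vector
$$
\Psi\in H^1(X^\circ,\Z_\ell)\otimes H^1(D,\Z_\ell)(1)
$$
reducing to $\sum m_ce_c\otimes g_c$.

The submodule $H^1(X_f,\Z_\ell)\otimes H^1(U,\Z_\ell)(1)$ has torsion free quotient, because both restriction maps are injective modulo $\ell$. Over $\Q_\ell$, the quotient is an extension of copies of $H^1(D)$ by
$$
H^1(J_f)^\vee\otimes\bigl(H^1(D)/H^1(U)\bigr).
$$
It is therefore Tate-free, and $\Psi$ lies in the submodule. By injectivity modulo $\ell$, its reduction there is still $\sum m_ce_c\otimes g_c$.

View $\Psi$ as a map $H^1(J_f,\Z_\ell)\to H^1(U,\Z_\ell)$, by Poincar\'e duality, and let $\psi$ be given by Lemma~\ref{lemm:tate}. The image of $\psi^*$ modulo $\ell$ consists of the sums $\sum m_c\lambda_cg_c$ with $\sum m_c\lambda_c=0$. The constraint can be dropped, since $\sum m_c\neq0$ in $\Z/\ell$ and $\sum m_cg_c=0$ in $L_f^*/\ell$.
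\end{proof}

\subsection{Isotropic classes}

Put $\KK=\Q_\ell(\mu_\ell)$. The next result is a form of the Castelnuovo--de Franchis theorem that does not use differential forms. The passage through rank one local systems follows the complex case \cite{Bea}; see \cite{EK} for jumping loci in positive characteristic. The final count of Betti numbers is in the spirit of \cite{BSS}.

\begin{prop}\label{prop:cdf}
Let $A$ be an abelian variety with an automorphism $\zeta$ such that $1+\zeta+\dots+\zeta^{\ell-1}=0$. Let $T$ be a smooth projective variety and $\alpha:T\to A$ a morphism inducing an injection on $H^1$. Let $V\subset H^1(A,\KK)$ be an eigenspace of $\zeta$. Suppose that for every nonzero $\eta\in V$ there is an $\omega\in H^1(T,\KK)$, linearly independent of $\eta$, with $\eta\cup\omega=0$. Then $\dim\alpha(T)\le1$.
\end{prop}

We prove a lemma first, under the same hypotheses.

\begin{lemm}\label{lemm:jump}
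For every character $\rho$ of finite order of the Tate module $T_\ell A$ we have $H^1(T,\rho)\neq0$.
\end{lemm}

\begin{proof}
Let $\pi$ be the pro-$\ell$ fundamental group of $T$ and $I\subset\Z_\ell[[\pi]]$ the augmentation ideal. Put
$$
R=\Z_\ell[[T_\ell A]],\qquad\mathcal M=R\,\hat\otimes_{\Z_\ell[[\pi]]}\,I.
$$
The $R$-module $\mathcal M$ is finitely generated. Maps from $\mathcal M$ to a compact $R$-module are the continuous crossed homomorphisms from $\pi$ to that module.

We use that the Malcev Lie algebra of $\pi$ over $\Q_\ell$ is quadratic. Precisely, it is the completed free Lie algebra on $H^1(T)^\vee$, modulo the ideal generated by the image of the dual of the cup product \cite[5.3]{W2}, \cite{Pri}; see also \cite{HuW}.

Take $\eta,\omega$ as in the proposition. Consider the pronilpotent Lie algebra $\KK\partial\oplus\KK[[z]]$, in which $\KK[[z]]$ is abelian and $[\partial,h]=zh$. Since $\eta\cup\omega=0$, the linear map
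$$
\gamma\mapsto\eta(\gamma)\partial+\omega(\gamma)
$$
respects the quadratic relations. Exponentiating, we obtain a crossed homomorphism $\pi\to\KK[[z]]$ for the character $e^{z\eta}$, with constant term $\omega$. Another one is $(e^{z\eta}-1)/z$, with constant term $\eta$. View elements of $R$ as measures on $T_\ell A$, acting on $\KK[[z]]$ through
$$
\mu\mapsto\int e^{z\eta}\,d\mu.
$$
The two crossed homomorphisms then give a nonzero $R$-linear map $\bigwedge^2\mathcal M\to\KK[[z]]$.

Suppose that $\mu\in R$ annihilates $\bigwedge^2\mathcal M$. Then $\int\eta^jd\mu=0$ for all $j\ge0$ and all $\eta\in V$. The functions $\eta^j$ span the algebra generated by $V$. This algebra separates the points of $T_\ell A$, which is a free $\Z_\ell[\zeta]$-module, since $V$ consists of the linear forms for one embedding $\Z_\ell[\zeta]\subset\KK$. By the nonarchimedean Stone--Weierstrass theorem \cite{Kap}, it is dense among continuous $\KK$-valued functions. Hence $\mu=0$.

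Thus $\bigwedge^2\mathcal M$ is faithful, and every fibre of $\mathcal M$ has dimension $\ge2$. The space of cocycles for $\rho$ therefore has dimension $\ge2$, while the space of coboundaries has dimension $\le1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cdf}]
Suppose that $\dim\alpha(T)\ge2$. The hypotheses persist on general hyperplane sections of dimension $\ge2$. So we may assume that $T$ is a surface and that $\alpha$ is generically finite onto its image. Put $d=\dim A$. For $n$ a power of $\ell$, let $T_n\to T$ be the pull-back of $n:A\to A$. Lemma~\ref{lemm:jump} gives
$$
b_1(T_n)\ge n^{2d}.
$$

The number of components of $T_n$ is bounded, since $\alpha^*$ is injective. Let $T'$ be a component, of degree $\delta$ over $T$. Fix a very ample class $H$ on $A$, and let $C\subset T'$ be the preimage of a general member of $|H|$ under the second projection $T'\to A$. By Bertini, $C$ is irreducible and remains connected in all connected \'etale covers of $T'$. Hence $H^1(T')$ injects into $H^1(C_{\rm red})$, and adjunction gives
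$$
b_1(T')\le2p_a(C_{\rm red})\le2+C^2+|K_{T'}\cdot C|.
$$
Since $n^*H$ is numerically equivalent to $n^2H$,
$$
C^2=\delta n^{-4}(\alpha^*H)^2,\qquad K_{T'}\cdot C=\delta n^{-2}K_T\cdot\alpha^*H.
$$
Summing over the components yields $b_1(T_n)=O(n^{2d-2})$, a contradiction.
\end{proof}

\subsection{Existence of pencils}

\begin{prop}\label{prop:pencil}
Suppose that the $g_c$ span an infinite subspace of $L^*/\ell$. Then there is a pencil $E\subset L$ such that $g_c\in E^*/\ell$ for all $c\in k_0$.
\end{prop}

\begin{proof}
We first show that any finite set of the $g_c$ comes from a pencil.

\smallskip
1. \emph{Two Jacobians.} Fix $Q\in k_0[x]$, of degree $\ell$ and with $\ell$ distinct roots in $k_0$. Let $U_0$ be a smooth model of
$$
L_0=L\bigl(\sqrt[\ell]{\xi(Q(t))}\bigr),
$$
and put $b=\dim H^2(U_0)$. Let $S\subset k_0$ be a finite set, disjoint from the roots of $Q$ and of cardinality divisible by $\ell$, such that the $g_c$ with $c\in S$ span a space of dimension
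$$
r>(\ell-1)b+2.
$$
Any finite subset of $k_0$ is contained in the union of such an $S$ and the roots of $Q$.

Put $P=\prod_{c\in S}(x-c)$. Choose $u$ by Lemma~\ref{lemm:poch}, with $V=H^1(U_0)$, and set
$$
f'=PQ/(x-u),\qquad f''=P/(x-u).
$$
Proposition~\ref{prop:jac} gives points $\psi'\in J_{f'}(L_{f'})$ and $\psi''\in J_{f''}(L_{f''})$. Both are defined over
$$
L_1:=L_0L_{f'}=L_0L_{f''}.
$$
The group $G=\Gal(L_1/L_0)$ has order $1$ or $\ell$. After removing a subset of codimension $\ge2$ from $U_0$, which changes neither $H^1$ nor $H^2$, the normalization $U_1$ of $U_0$ in $L_1$ is smooth.

Let $A'$ be the abelian subvariety generated by differences of points in the image of
$$
(\psi'\circ\gamma)_{\gamma\in G}:U_1\to\prod_{\gamma\in G}J_{f'}.
$$
After a translation we get a morphism $\alpha':U_1\to A'$. It embeds $H^1(A')$ into $H^1(U_1)$, equivariantly for $G$. Define $A''$ and $\alpha''$ from $\psi''$ in the same way. The modules $H^1(A')$, $H^1(A'')$ and $H^1(U_0)=H^1(U_1)^G$ are pairwise disjoint. In particular, $G$ has no invariants in the first two.

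The kernel of $L^*/\ell\to L_1^*/\ell$ has dimension $\le2$. So Proposition~\ref{prop:jac} implies that $2\dim A'$ and $2\dim A''$ are at least $r-2$. It follows that $|G|=\ell$, and that a generator $\zeta$ satisfies $1+\zeta+\dots+\zeta^{\ell-1}=0$ on $A'$ and $A''$. Every eigenspace of $\zeta$ in $H^1(A'',\KK)$ has dimension
$$
2\dim A''/(\ell-1)>b.
$$

\smallskip
2. \emph{Cup products.} Let $V'\subset H^1(A',\KK)$ and $V''\subset H^1(A'',\KK)$ be eigenspaces with mutually inverse eigenvalues. For nonzero $\eta\in V'$, the cup product with $\eta$ maps $V''$ to
$$
H^2(U_1,\KK)^G=H^2(U_0,\KK).
$$
Since $\dim V''>b$, it kills some nonzero $\omega\in V''$.

Let $T$ be a smooth projective alteration of a compactification of $U_1$. The maps $\alpha',\alpha''$ extend to $T$ and remain injective on $H^1$. On $T$ the product $\eta\cup\omega$ vanishes generically, so it is a combination of divisor classes. It also lies in the $\KK$-span of the image of $H^1(A')\otimes H^1(A'')$. By disjointness, this image meets the span of the divisor classes trivially. Hence $\eta\cup\omega=0$ on $T$. The classes $\eta,\omega$ are independent, again by disjointness. By Proposition~\ref{prop:cdf}, the image of $\alpha'$ is a curve.

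\smallskip
3. \emph{Descent.} Restriction identifies $G$ with $\Gal(L_{f'}/L)$. By step 2, the conjugates of $\psi'$ are defined over a $G$-stable pencil $E'\subset L_{f'}$. The action of $G$ on $E'$ is nontrivial, since it is nontrivial on $H^1(A')$. Thus $E=E'\cap L$ is a pencil in $L$, and $L_{f'}=LE'$. By Proposition~\ref{prop:jac}, for each root $c$ of $PQ$ the class $g_c$ comes from $E'$ over $L_{f'}$. So $L(\sqrt[\ell]{g_c})$ lies in $LE^{\rm sep}$. As $L/E$ is regular, $g_c\in E^*/\ell$.

\smallskip
4. \emph{Finiteness.} Fix four independent classes among the $g_c$, and let $\tilde L/L$ be the Kummer extension they define. If a pencil $E$ contains these classes, its algebraic closure $\tilde E$ in $\tilde L$ is Galois over $E$ with group $(\Z/\ell)^4$. This group does not act faithfully on a curve of genus $\le1$. By Severi's theorem, a function field over $k$ has only finitely many one-dimensional subfields of genus $\ge2$ over which it is separable \cite{Sam}. Since $E=\tilde E\cap L$, there are only finitely many such $E$. Every finite set of the $g_c$ lies in one of them, so one of them contains all the $g_c$.
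\end{proof}

\section{Galois theory}

\subsection{Commuting pairs}\label{sect:pairs}

Following \cite{BT02,Top}, call $\sigma,\tau\in\Hom(K^*/\pm1,\Lambda)$ a \emph{c-pair} if
$$
\sigma(f)\tau(1-f)=\sigma(1-f)\tau(f)\qquad\text{for all }f\in K\setminus\{0,1\}.
$$
For $K\supset k$, the c-pairs are exactly the commuting pairs. This follows from the Merkurjev--Suslin theorem; see \cite{Top}.

For a valuation $w$ of $K$, let $\cI_w\subset\cD_w$ be the groups of those characters that vanish on $\cO_w^*$, respectively on $1+\mm_w$. An element of $\cI_w$ and an element of $\cD_w$ always form a c-pair. We need the converse, which is the main theorem of \cite{BT02}, in its version modulo $\ell$ for arbitrary fields.

\begin{thm}[\cite{Efr,Top}]\label{thm:pairs}
Let $\Lambda=\Z/\ell$ and let $\sigma,\tau$ be a c-pair. There is a valuation $w$ such that $\sigma,\tau\in\cD_w$ and the image of $\langle\sigma,\tau\rangle$ in $\cD_w/\cI_w$ is cyclic.
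\end{thm}

\subsection{Central elements}

The following consequence is also in \cite{Top}; we include the argument.

\begin{lemm}\label{lemm:center}
Let $\Lambda=\Z/\ell$. Suppose that $\sigma$ forms a c-pair with every element of a group of characters $\cD$, and that some $\tau_1,\tau_2\in\cD$ do not form a c-pair. Then $\sigma\in\cI_w$ and $\cD\subset\cD_w$ for some valuation $w$.
\end{lemm}

\begin{proof}
If $w_1,w_2$ are incomparable, with finest common coarsening $w_{12}$, the approximation theorem gives $\cD_{w_1}\cap\cD_{w_2}=\cI_{w_{12}}$. For $\tau\in\cD$, let $w_\tau$ be given by Theorem~\ref{thm:pairs}. Either $\sigma$ or some $\tau+j\sigma$ lies in $\cI_{w_\tau}$.

Suppose that $\sigma$ lies in no $\cI_w$. Then $w_{\tau_1},w_{\tau_2}$ are comparable; say the first is coarser. Now $\tau_2\in\cD_{w_{\tau_1}}$ forms a c-pair with $\tau_1+j\sigma$, hence with $\tau_1$. This is a contradiction.

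The valuation rings of the $w$ with $\sigma\in\cI_w$ thus form a nonempty directed family. Let $w$ be given by their union; it is the coarsest such valuation. Every $w_\tau$ is comparable with $w$. If $w_\tau$ refines $w$, then $\tau\in\cD_w$. If it is strictly coarser, then $\tau+j\sigma\in\cI_{w_\tau}\subset\cI_w$, and again $\tau\in\cD_w$.
\end{proof}

\section{Valuations}\label{sect:val}

\subsection{Lifting divisors}

Let $\xi:K^*\to L^*/\ell$ be a Steinberg homomorphism. A \emph{realized subfield} is a field $F_0\subset F_1\subset K$ together with an $F_0$-embedding into $L^i$ that induces $\xi$ on $F_1^*$. We identify $F_1$ with its image.

\begin{lemm}\label{lemm:lift}
For every divisor $v$ of $L$ there is a valuation $\tv$ of $K$ such that
\begin{itemize}
\item[(a)] if $\tv(f)=0$, then $v(\xi(f))=0$;
\item[(b)] if $\tv(f-1)>0$, then $\xi(f)_v=0$;
\item[(c)] if $b$ lies in a realized subfield and $v(b)\ge0$, then $\tv(b)\ge0$.
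\end{itemize}
\end{lemm}

In particular, in (c), $v(b)=0$ implies $\tv(b)=0$. If $v(b)$ is a power of $p$, then $\tv(b)>0$, by (a).

\begin{proof}
The restriction of $v$ to $k(x_1,x_2)$ is trivial or a divisor. So there is a $v$-unit $z\in F_0$ with residue $\bar z\notin k$. Let $\sigma=v\circ\xi$, and let $\cD$ be the group of characters of $K^*$ that factor through $f\mapsto\xi(f)_v$. By \eqref{eqn:st}, $\sigma$ forms a c-pair with all of $\cD$. Choose $c,c'\in k_0$ with $[\bar z-c]$ and $[\bar z-c']$ independent. Evaluating on $(z-c)/(c'-c)$ shows that $\cD$ contains two characters that are not a c-pair. Lemma~\ref{lemm:center} gives (a) and (b).

For (c), suppose that $v(b)\ge0>\tv(b)$. If $\bar b\notin k$, then (b) gives $[\bar b-c]=[\bar b]$ for the infinitely many $c\in k_0$ with $\tv(c)\ge0$. This is impossible. In particular $\tv(z)\ge0$. If $\bar b\in k$, the same argument applies to $b+z$.
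\end{proof}

\subsection{Existence of places}\label{sect:places}

\begin{proof}[Proof of Theorem~\ref{thm:st}]
Uniqueness is Lemma~\ref{lemm:unique}, and we may take $\Lambda=\Z/\ell$.

\smallskip
1. \emph{Reduction.} Consider the valuation rings of $K$ that contain $F_0$ and satisfy $\xi(1+\mm)=0$. The intersection of a chain of such rings is another one, so there is a minimal one. The restriction of $\xi$ to its units defines a Steinberg homomorphism on its residue field. Replacing $K$ by that field, we may assume:
\begin{itemize}
\item[(M)] a valuation of $K$, trivial on $F_0$ and with $\xi(1+\mm)=0$, is trivial.
\end{itemize}
Let $F_1$ be a maximal realized subfield; it is perfect. We must show that $F_1=K$. Suppose that $t_0\in K\setminus F_1$.

\smallskip
2. \emph{The pencil.} A component of the fibre $x_2=\lambda$, for general $\lambda\in k_0$, gives a divisor $v_0$ with $v_0(x_2-\lambda)=1$ on which $x_1$ has nonconstant residue $\bar x_1$. Inverting $t_0$ if necessary, assume that $\tv_0(t_0)\ge0$, and put
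$$
t=x_1+(x_2-\lambda)t_0\notin F_1.
$$
Then $\tv_0(t-x_1)>0$. By Lemma~\ref{lemm:lift}, the classes $g_c=\xi(t-c)$ satisfy
$$
(g_c)_{v_0}=[\bar x_1-c],\qquad c\in k_0.
$$
They therefore span an infinite space. By Proposition~\ref{prop:pencil}, they lie in $E^*/\ell$ for a pencil $E=k(\Gamma)$, with $\Gamma$ a smooth projective curve.

\smallskip
3. \emph{The function $\theta$.} The divisor $v_0$ is trivial on $E$, since otherwise all $(g_c)_{v_0}$ would lie in a cyclic group. Thus $E\subset Lv_0$. Take a smooth model of $Lv_0$ that maps to $\Gamma$ and on which $\bar x_1$ is regular. Since the $g_c$ span an infinite space, there are infinitely many $y\in\Gamma$ such that $\ord_y(g_c)\neq0$ in $\Z/\ell$ for some $c$. For almost all of them, the components of the fibre over $y$ have multiplicities prime to $\ell$, so $\bar x_1-c$ vanishes on the whole fibre.

Hence $\bar x_1$ is constant on infinitely many fibres, and is purely inseparable over $E$. Let $\theta\in E^i\subset L^i$ be the element with residue $\bar x_1$. All differences $g_c-[\theta-c]$ lie in the finite kernel $N$ of $E^*/\ell\to(Lv_0)^*/\ell$.

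\smallskip
4. \emph{A limit valuation.} Fix a smooth model of $L$ mapping to $\Gamma$. For almost all $y\in\Gamma$, the fibre over $y$ is a divisor $v_y$ extending $\ord_y$, the number $\ord_y(\theta-\theta(y))$ is a power of $p$, and $\ord_y$ vanishes on $N$. Let $\mathcal Y$ be the infinite set of such $y$ with $\theta(y)\in k_0$.

For $y\in\mathcal Y$, we have $v_y(g_c)\neq0$ exactly when $c=\theta(y)$. By Lemma~\ref{lemm:lift}(a), the element $t-\theta(y)$ is not a $\tv_y$-unit, and neither is its ratio with any other $t-c$. Since $\tv_y$ is trivial on $k_0$, this forces
\begin{equation}\label{eqn:close}
\tv_y(t-\theta(y))>0.
\end{equation}

Choose a nonprincipal ultrafilter on $\mathcal Y$. Let $\nu$ be the valuation of $K$ whose ring consists of the $f$ with $\tv_y(f)\ge0$ for $y$ in a member of the ultrafilter. It is trivial on $F_1$, by Lemma~\ref{lemm:lift}(c).

If $z\in L^*/\ell$ and $z_{v_y}=0$ for infinitely many $y$, then $z\in E^*/\ell$. Indeed, otherwise $L(\sqrt[\ell]z)/E$ is regular, and almost all of its fibres are irreducible. So Lemma~\ref{lemm:lift}(b) gives
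$$
\xi(1+\mm_\nu)\subset E^*/\ell.
$$

\smallskip
5. \emph{Extension of $F_1$.} Let $P\in F_1[x]$ and write $c=\theta(y)$. For almost all $y\in\mathcal Y$, the coefficients of $P$ are integral for both valuations, so by \eqref{eqn:close}
$$
\tv_y(P(t)-P(c))>0,\qquad v_y(P(\theta)-P(c))>0.
$$
If $P(\theta)\neq0$, then $P(c)\in F_1$ is a unit for $v_y$ and $\tv_y$, for almost all $y$. Thus $P(t)$ is a $\nu$-unit and $\xi(P(t))_{v_y}=[P(\theta)]_{v_y}$. Consequently
$$
\xi(P(t))-[P(\theta)]\in E^*/\ell.
$$
If $\theta$ is algebraic over $F_1$, let $P$ be its minimal polynomial, which is separable. For almost all $y$, the value $v_y(P(c))=v_y(\theta-c)$ is a power of $p$. Hence $\tv_y(P(c))>0$, and $\nu(P(t))>0$.

It follows that $\nu(t)\ge0$, and that $F_1$ and the residue of $t$ generate a subfield of the residue field of $\nu$ isomorphic to $F_1(\theta)$. Let $\cO\subset\cO_\nu$ be its preimage, with the resulting map $f\mapsto\bar f\in L^i$. The group $\cO^*$ is generated by $1+\mm_\nu$ and the $P(t)$ with $P(\theta)\neq0$. So $\xi(f)-[\bar f]\in E^*/\ell$ for all $f\in\cO^*$, and Lemma~\ref{lemm:rigid}(b) gives $\xi(f)=[\bar f]$.

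In particular $\xi(1+\mm_\nu)=0$, and $\nu$ is trivial by (M). Then $\cO=F_1(t)$ is a realized subfield, contrary to the maximality of $F_1$.
\end{proof}

\subsection{Sections}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k_0=k$ and algebraically independent $x_1,x_2\in F$. Since $L^*/k^*$ is free abelian, $\hat L^*$ is the group of continuous homomorphisms $\G^a_L\to\Lambda$. Define $\xi:K^*\to\hat L^*$ by
$$
\sigma(\xi(f))=\phi(\sigma)(f).
$$
Then $\xi(b)=[b]$ for $b\in F^*$.

Suppose that $\phi$ preserves commuting pairs. For a divisor $v$ of $L$ and $\tau\in\cD_v$, the characters $v,\tau$ form a c-pair, and hence so do $\phi(v),\phi(\tau)$. The group $L^*/k^*(1+\mm_v)$ is free abelian, so these $\tau$ separate the points of its completion. This proves \eqref{eqn:st}. Theorem~\ref{thm:st} gives a unique place $\wp$ inducing $\xi$. It is identical on $F$, by Lemma~\ref{lemm:unique} applied to $\xi|_{F^*}$.

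Conversely, let $\wp$ be as in the theorem and $\sigma,\tau$ a c-pair. If $\wp(f)\neq0,1,\infty$, the identity for $\phi(\sigma),\phi(\tau)$ at $f$ is the identity for $\sigma,\tau$ at $\wp(f)$. If $\wp(f)$ is $0$ or $1$, both characters vanish on $1-f$ or on $f$. If $\wp(f)=\infty$, each takes equal values on $f$ and $1-f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:brt}]
Take $F=L=k(Y)$ and $K=k(X)$. By properness, the place $\wp$ has a center on the generic fibre, which is an $L^i$-point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Let $k$ be the algebraic closure of $k_0$ inside an algebraic closure of $L$, and let $x_1,x_2\in F$ be algebraically independent over $k_0$. The given map in degree $1$ yields a homomorphism
$$
\xi:(K^i)^*\to(Lk)^*/\ell.
$$
Compatibility with degree $2$ gives $\xi(f)\cup\xi(1-f)=0$. So $\xi$ is a Steinberg homomorphism relative to $k_0^i(x_1,x_2)$. By Theorem~\ref{thm:st}, it is induced by a place with values in $(Lk)^i\cup\{\infty\}$. By uniqueness, this place is identical on $F$ and invariant under $\operatorname{Aut}(Lk/L)$. It therefore takes values in $L^i\cup\{\infty\}$. The last assertion follows by taking $L=F$ and $K=F(X)$.
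\end{proof}

\end{document}
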